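\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb,amsthm,amsmath,amscd}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{Main}{The Blow-analytic Deformation Theorem}
\newtheorem*{Finite}{The Finiteness Theorem}
\newtheorem*{Count}{The Countability Theorem}
\newtheorem*{Flem}{The Fundamental Lemma}
\newtheorem*{Princ}{The Canonical Principalization Theorem}
\newtheorem*{Nested}{The Nested Approximation Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{attention}[thm]{Attention}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CJ}{\mathcal{J}}
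\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pt}{\partial}
\newcommand{\tPhi}{\widetilde{\Phi}}
\newcommand{\tG}{\widetilde{\Gamma}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\begin{abstract}
Every Zariski equi-singular family of real or complex hypersurface
germs has a simultaneous resolution, by blowings-up with smooth
centres, carrying a real analytic trivialization which \textit{descends}
to a topological trivialization of the family. The dimension is
arbitrary and the singularities need not be isolated. As consequences,
Kuo's finiteness theorem holds for all analytic families of function
germs, and there are only countably many blow-analytic types.
\end{abstract}

\title[Blow-analytic Equi-singularity in $\mathcal{O}_n$]
{Puiseux Frames, Simultaneous Resolution\\ and Blow-analytic
Equi-singularity in $\mathcal{O}_n$}
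\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Kuo's approach to classification rests on one idea: an equi-singular
family should become analytically trivial on a resolution, and the
trivialization upstairs should come down to a homeomorphism. Such a
family is \textit{blow-analytically trivial}. He proved in \cite{kuo}
that a family of real function germs with \textit{isolated}
singularities has this property along the strata of a locally finite
stratification of the parameter space.

The existence of such trivializations for \textit{non-isolated}
singularities is called the main open problem of Kuo's theory in
\cite{survey}. (See also \cite{FKK} and the introduction of \cite{PP}.)
We prove here that they exist, in all dimensions, over $\R$ and over
$\C$.

\smallskip

The difficulty can be seen by comparing two families:
\begin{equation}\label{twofamilies}
Q_1:=xy(x-y)(x-(2+t)y),\qquad Q_2:=u(x^3+txy^2)+vy^3 .
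\end{equation}
Each has a simultaneous resolution. For Whitney's family $Q_1$, every
trivialization upstairs which preserves the exceptional divisor comes
down. For $Q_2$ none does, because $Q_2=0$ is not even topologically
trivial (\S\ref{App2}). So the resolution and the trivialization have to
be constructed together.

\smallskip

Definitions are given in \S\ref{Defs}. The \textit{Blow-analytic
Deformation Theorem}, stated in \S\ref{Thms}, says that Zariski
equi-singularity is sufficient. The \textit{Finiteness Theorem} and the
\textit{Countability Theorem}, at the end of \S\ref{Thms}, follow from
it.

The main step is the Fundamental Lemma of \S\ref{Frames}. We separate
the Puiseux roots cluster by cluster, using only smooth centres, and keep
track of enough holomorphic vector fields upstairs. In \S\ref{ProofMain}
the trivialization of \S\ref{Down} is written as a composition of their
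flows, with times that are real analytic functions on the resolution.

\smallskip

Our starting point is the paper \cite{KP} of Kuo and Paunescu. They
trivialize almost Morse stable families in two variables, possibly
non-reduced, by homeomorphisms that carry analytic arcs to analytic arcs,
using the tree of Puiseux roots (\cite{kuo-lu}). Our frames are a
relative version of the bars of that tree.

In all dimensions, Zariski equi-singular families are topologically
trivial (Varchenko \cite{varchenko}) and arc-wise analytically trivial
(Parusi\'nski and P\u{a}unescu \cite{PP}). \textit{The homeomorphism we
use is that of} \cite{PP}, a form of Whitney's interpolation
(\cite{whitney}), up to the choice of symmetric functions. What is new is
that it lifts. For Nash families, \cite{PP} and \cite{BM1} already show
that the germs along a stratum are pairwise blow-Nash equivalent
(\cite{campesato}), but this gives no trivialization of a simultaneous
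resolution. Koike \cite{koike} treats families of real algebraic sets of
dimension at most three, with semi-algebraic homeomorphisms upstairs.

The resolution follows Jung's strategy, as proposed by Lipman
\cite{lipman}. Villamayor \cite{villamayor} obtained an equi-resolution
along these lines, by way of Galois covers and quotient singularities,
without a trivialization that descends. (Compare \cite{GP}.) Our use of
ramified covers is taken from this tradition.

\section{Zariski Systems And Logarithmic Isotopies}\label{Defs}

\begin{conv}
We write $\K$ for $\R$ or $\C$, $x=(x_1,\dots,x_n)$, and $T=(\C^m,0)$,
with coordinates $t$. Real germs are complexified, and $V(g)$ is the
\textit{complex} zero set of $g$. A manifold $M$ mapped properly onto
$(\C^n\times T,0)$ is regarded as a germ along the compact fibre over the
origin; $M_t$ is the part of $M$ over $t$. In a ring, $a\sim b$ means
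that $a$ is $b$ times a unit.
\end{conv}

\begin{defi}\label{system}
A \textit{Zariski system} is a sequence of Weierstrass polynomials
$$F_i\in \C\{t,x_1,\dots,x_{i-1}\}[x_i],\qquad d_i:=\deg F_i\geq 0,\qquad
1\leq i\leq n,$$
such that $F_i$ has the same number of distinct roots over all points,
near $0$, at which $F_1\cdots F_{i-1}\ne 0$. We put $F:=F_1\cdots F_n$.
\end{defi}

A hypersurface which is equi-singular along $T$ in the sense of Zariski
(\cite{zariski}, \cite{survey}) gives such a system: $F_n$ is its
equation, and $F_{i-1}$ is the Weierstrass polynomial of the discriminant
of the square-free part of $F_i$. The projections need not be generic, or
even transverse.

\smallskip

Let $M\to T$ be a submersion. A divisor $E\subset M$ has \textit{relative
normal crossings} if its components are smooth and, at each point, their
equations $u_1,\dots,u_s$, together with $t$, are part of a coordinate
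system.

\begin{defi}
Let $L\subset M_0$ be the fibre over the origin. A \textit{logarithmic
isotopy} of $(M,E)$ is a real analytic map-germ, along $L\times\{0\}$,
$$\tPhi:M_0\times T\to M,\qquad \tPhi(\alpha,t)\in M_t,\qquad
\tPhi(\alpha,0)=\alpha,$$
holomorphic in $t$, such that for each local equation $u$ of a component
of $E$,
\begin{equation}\label{log}
u(\tPhi(\alpha,t))=u(\alpha)\,U(\alpha,t),
\end{equation}
where $U$ is real analytic, complex valued, and nowhere zero.
\end{defi}

\textit{A logarithmic isotopy is a real analytic isomorphism.} Indeed,
its differential is invertible along the compact set $L\times\{0\}$, on
which it is injective.

\smallskip

Over $\C$, a \textit{modification} is a proper surjective holomorphic map
of manifolds which is an open embedding outside a nowhere dense closed
set. Over $\R$, it is a proper surjective analytic map of manifolds having
a complexification which is an open embedding outside such a set.

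Two real germs $f,g:(\R^n,0)\to(\R,0)$ are \textit{blow-analytically
equivalent} if $f=g\circ h$, where the homeomorphism $h$ is induced by an
analytic isomorphism between two modifications of $(\R^n,0)$. This is an
equivalence relation (\cite{kuo}; see also \cite{KoP}).

\begin{defi}\label{BAT}
A $\K$-analytic family $f(x,t)$, $f(0,t)\equiv0$, with $t$ in a manifold
$Z$, is \textit{blow-analytically trivial} at $t_0$ if there exist:
\begin{enumerate}
\item a proper $\K$-analytic map $\sigma:X\to(\K^n\times Z,(0,t_0))$, with
$X\to Z$ a submersion, which is a modification over each $t$;
\item a real analytic isomorphism $X_{t_0}\times Z\to X$ over $Z$, which
induces a homeomorphism $(x,t)\mapsto(h_t(x),t)$ with $h_t(0)=0$ and
$f(h_t(x),t)=f(x,t_0)$.
\end{enumerate}
\end{defi}

\section{The Blow-analytic Deformation Theorem}\label{Thms}

\begin{Main}
Let $F_1,\dots,F_n$ be a Zariski system. There exist a finite composition
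of blowings-up $\sigma:M\to(\C^n\times T,0)$, a homeomorphism
$\Phi(x,t)=(\Phi_t(x),t)$ with $\Phi_0=\id$, and a real analytic
isomorphism $\tPhi$, such that
$$\begin{CD}
M_0\times T @>{\tPhi}>> M\\
@V{\sigma\times\id}VV @VV{\sigma}V\\
(\C^n\times T,0) @>{\Phi}>> (\C^n\times T,0)
\end{CD}$$
commutes. They have these properties.
\begin{enumerate}
\item Every centre is smooth, lies over $V(F)$, and is mapped submersively
to $T$. The divisor $E:=\sigma^{-1}(V(F))$ has relative normal crossings.
\smallskip
\item $\tPhi$ is a logarithmic isotopy of $(M,E)$. Hence
$|g(\Phi(x,t))|$ and $|g(x,0)|$ are comparable for every factor $g$ of
$F$, and $\Phi$ trivializes $V(g)$.
\smallskip
\item If $F_i$ vanishes on $\{0\}\times T$ whenever $d_i>0$, then
$\Phi_t(0)=0$. If $F_1=x_1$, then $\Phi$ preserves the coordinate $x_1$.
\smallskip
\item If the $F_i$ are real, then so are the centres, the branches of $E$
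at real points, $\Phi$ and $\tPhi$. The statement therefore holds for the
real loci as well.
\end{enumerate}
\end{Main}

This gives a blow-analytic form of the local Whitney fibering theorem of
\cite{PP}.

\begin{cor}\label{fibering}
Given finitely many analytic set-germs in $(\K^n,0)$, a neighbourhood of
$0$ has a locally finite partition into analytic manifolds, compatible
with the sets, with the following property. Near each of its points, each
manifold is a leaf $t\mapsto\Phi(0,t)$ of a homeomorphism $\Phi$ as in the
theorem, and $\Phi$ trivializes all the given sets.
\end{cor}

\begin{attention}
The centres lie over $V(F)$, which contains the cylinders over the
discriminants. \textit{We do not claim that they can be confined to the
singular locus of} $V(F_n)$. Kuo's notion of modification does not require
this. The modifications in the next theorem are obtained as strict
transforms. They are smooth, but the centres that produce them may be
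singular.
\end{attention}

\begin{Finite}
Let $P$ be a $\K$-analytic manifold of dimension $m$. Let $f$ be
$\K$-analytic near $\{0\}\times P\subset\K^n\times P$, with
$f(0,t)\equiv0$. There are closed analytic sets
$$P=P_m\supset P_{m-1}\supset\cdots\supset P_{-1}=\emptyset$$
such that each $P_j-P_{j-1}$ is a manifold, and the family over it is
blow-analytically trivial at every point.

In particular, for $\K=\R$, only finitely many blow-analytic types occur
over a compact subset of $P$.
\end{Finite}

\begin{Count}
Every real analytic germ $(\R^n,0)\to(\R,0)$ is blow-analytically
equivalent to a Nash germ. The set of all blow-analytic types is
countable.
\end{Count}

Fichou and Shiota \cite{FS} proved countability for \textit{almost}
blow-analytic equivalence, in which the isomorphism upstairs need not come
down. They also showed that this does not imply blow-analytic equivalence.

\section{Puiseux Frames}\label{Frames}

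The Deformation Theorem is proved by induction on $n$. For $n=0$ take
$M=T$. \textit{In \S\S\ref{Frames}--\ref{ProofMain} we assume it for}
$F_1,\dots,F_{n-1}$, and denote the resulting objects by
$$\sigma':N\to(\C^{n-1}\times T,0),\qquad D\subset N,\qquad \Phi',\qquad
\tPhi'.$$
If $d_n=0$ we take their products with $\C$. Otherwise, write $z:=x_n$,
and replace $F_n$ by its square-free part, of degree $d\geq1$. Its
discriminant, pulled back to $N$, vanishes only on $D$. Put $e:=d!$.

\smallskip

Take $q\in N$ over the origin. Choose coordinates $y_j$ at $q$, the last
$m$ of them being $t$, with $D=\{y_1\cdots y_r=0\}$. Let
$$A:=\C\{y_1^{1/e},\dots,y_r^{1/e},y_{r+1},\dots\}.$$
Let $\mm$ be its maximal ideal and $G$ its Galois group over $\OO_q$. A
\textit{monomial} is a product of non-negative powers of
$y_1^{1/e},\dots,y_r^{1/e}$. The commuting derivations
$$\xi_j:=y_j\,\pt/\pt y_j\quad(j\leq r),\qquad
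\xi_j:=\pt/\pt y_j\quad(j>r)$$
of $A$ commute with $G$, and preserve $\mu A$ for every monomial $\mu$.

By the Abhyankar--Jung Theorem the roots $a_1,\dots,a_d$ of $F_n$ lie in
$A$, hence in $\mm$. Each $a_i-a_j$, $i\ne j$, divides the discriminant,
so it is a monomial times a unit. If two such elements have a difference
of the same kind, one of them divides the other. Applying this to
$a_i-a_j$ and $a_i-a_l$, we find that
\begin{equation}\label{principal}
(a_i-a_j)_{i,j\in S}\ \text{ is generated by a monomial, if }\ |S|\geq2.
\end{equation}

Now let $X\to N\times\C$ be a composition of blowings-up with smooth
centres. Let $E_X$ be a normal crossing divisor on $X$ containing the
inverse image of $D\times\C$. Take $p\in X$ over $(q,0)$. Adjoining to
$\OO_p$ the $e$-th roots of the equations of the branches of $E_X$ gives a
regular local ring $(A_p,\mm_p)$, with
\begin{equation}\label{normal}A_p\cap\Frac\OO_p=\OO_p.\end{equation}
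The map $\OO_q\to\OO_p$ extends to a local embedding $A\to A_p$; we fix
one. If $p'$ lies over $p$ on a later blowing-up, we embed $A_p$ in
$A_{p'}$ in the same way.

A vector field is \textit{logarithmic} at $p$ if it is holomorphic and
tangent to $E_X$. It then acts on $A_p$, and preserves the ideal generated
by any monomial.

\begin{defi}\label{frame}
A \textit{Puiseux frame} $(H,c,\mu,S)$ at $p$ consists of a subgroup
$H\subset G$ with $A^H\subset\OO_p$, an element $c\in A^H$, an element
$\mu$ which is a monomial or zero, and a subset $S\subset\{1,\dots,d\}$.
With $\zeta:=z-c$, we require:

\smallskip
(F1) For $i\notin S$, $a_i-c$ is a monomial times a unit of $A$, and
$\zeta\in(a_i-c)\mm_p$.

\smallskip
(F2) The frame is of one of two kinds.

\textit{Disc}: $\mu\ne0$, $\zeta\in\mu\mm_p$, and $a_i-c\in\mu\mm$ for
$i\in S$. For $i\notin S$, $a_i-c$ divides $\mu$ in $A$; if there are such
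$i$, then $a_i-c\sim\mu$ for one of them.

\textit{Annulus}: $S\ne\emptyset$, $\mu\in\zeta\mm_p$, and
$a_i-c\in\mu A$ for $i\in S$.

\smallskip
(F3) The \textit{fields of the frame},
\begin{equation}\label{fields}
\xi_j^c:=\xi_j+\xi_j(c)\,\pt_z,\qquad \zeta\,\pt_z,\qquad
h\,\pt_z\quad(h\in(\mu A)^H),
\end{equation}
are logarithmic at $p$. The last group is included for a disc only.
\end{defi}

Note that $\xi_j^c(\zeta)=0$. In $A_p$ we have $z-a_i\sim a_i-c$ for
$i\notin S$. For an annulus we also have $z-a_i\sim\zeta$ for $i\in S$.

\begin{example}
Take $F_1=x$, $F_2=z^2-x$, and make the ideal $(z^2,x)$ principal by two
blowings-up. Where $x/z^2$ vanishes, $(G,0,x^{1/2},\{1,2\})$ is an
annulus. Where $z^2/x$ vanishes, $(G,0,x^{1/2},\emptyset)$ is a disc, and
its fields are generated by $x\pt_x$, $z\pt_z$, $x\pt_z$. The field
$x^{1/2}\pt_z$ is not available there. The group $H$ records this.
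\end{example}

\textit{Next we define the ideals to be blown up.} For $1\leq k\leq d$ and
$J\subset\{1,\dots,d\}$, $|J|=k$, put $f_J:=\prod_{i\in J}(z-a_i)$. Let
$I_k$ be the ideal of $A_p$ generated by these products, and let
$r_k:=\max|f_J|$. This is a function on $\C^n\times T$, vanishing only on
$V(F_n)$, and $r_d=|F_n|$.

Put $\ell:=\binom dk$. The functions $(\sum_Jf_J^{\,j})^{\ell!/j}$,
$1\leq j\leq\ell$, are holomorphic on $\C^n\times T$. The largest of their
moduli is comparable with $r_k^{\ell!}$, because the first $\ell$ power
sums have no common zero in $\C^\ell-\{0\}$. Hence, on any $X$ as above,
the holomorphic germs bounded by a constant times $r_k^{\ell!}$ form the
integral closure of a coherent ideal. This is again a coherent ideal
(\cite{LT}); we call it $\CJ_k$.

Start with $M^0:=N\times\C$, $E^0:=D\times\C$. For $1\leq k\leq d$, let
$M^k\to M^{k-1}$ be the canonical principalization (\S\ref{App1}) of the
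product of $\CJ_k$ and the reduced ideal of $E^{k-1}$. Let $E^k$ be the
support of the total transform of this product.

\begin{lem}\label{twofacts}
Let $p\in M^{k-1}$ lie over the origin, and $p'\in M^k$ over $p$.

\textup{(a)} A logarithmic field at $p$ which preserves $I_k$ lifts to a
logarithmic field at $p'$. It is tangent to all the intermediate centres.

\textup{(b)} The ideal $I_kA_{p'}$ is principal.
\end{lem}

\begin{proof}
(a) Along the flow, lifted to the ramified cover, the $f_J$ satisfy a
linear differential system. So the flow changes $r_k$ by a bounded factor,
and preserves $\CJ_k$. It also preserves $E^{k-1}$. Apply Lemma
\ref{liftfield}.

(b) The ideal $\CJ_k\OO_{p'}$ has a generator $g$, and $|g|$ is comparable
with $r_k^{\ell!}$. The quotients $f_J^{\ell!}/g$ are bounded, hence lie
in $A_{p'}$, and one of them is a unit. The corresponding $f_J$ divides
all the others.
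\end{proof}

\begin{Flem}
Every point of $M^k$ over the origin has a Puiseux frame which is either
an annulus, or a disc with $|S|\leq d-k$. All centres of $M^k\to M^0$ are
mapped submersively to $T$.
\end{Flem}

\begin{proof}
For $k=0$, $(G,0,1,\{1,\dots,d\})$ is a disc. Let $k\geq1$, let
$p'\in M^k$ lie over $p\in M^{k-1}$, and let $(H,c,\mu,S)$ be the frame at
$p$ given by induction.

\medskip

\textit{First, suppose the frame is an annulus, or a disc with}
$|S|\leq d-k$. We claim that its fields preserve $I_k$.

For an annulus, each $z-a_i$ is a unit times a monomial or a unit times
$\zeta$, and the claim is clear. For a disc, there are at least $k$
indices outside $S$, and $z-a_i$ divides $z-a_j$ whenever $i\notin S$,
$j\in S$. So $I_k$ is generated by the $f_J$ with $J\cap S=\emptyset$,
which are monomials times units.

By Lemma \ref{twofacts}(a), the same data form a frame at $p'$.

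\medskip

\textit{Now suppose the frame is a disc with} $|S|=d-k+1$. The set $S$
consists exactly of the $i$ with $a_i-c\in\mu\mm$, so $H$ permutes these
roots. Let
$$c_1:=\frac1{|S|}\sum_{i\in S}a_i\in A^H,\qquad\zeta_1:=z-c_1.$$
Let $\nu$ be the monomial in (\ref{principal}), or $\nu:=0$ if $|S|=1$.
Then
$$c_1-c\in\mu\mm,\qquad\nu\in\mu\mm,\qquad(a_i-c_1)_{i\in S}=\nu A.$$
In particular (F1) still holds with $c_1$ in place of $c$. There are
$k-1$ indices outside $S$, so the divisibility used above gives
\begin{equation}\label{Ik}
I_k=(\zeta_1,\nu)\cdot\prod_{i\notin S}(z-a_i).
\end{equation}

Consider the fields
\begin{equation}\label{newfields}
\xi_j^{c_1},\qquad\zeta_1\pt_z,\qquad h\,\pt_z\quad(h\in(\nu A)^H).
\end{equation}
They are logarithmic at $p$, because $c_1-c$, $\xi_j(c_1-c)$ and $h$ all
lie in $(\mu A)^H$. They preserve $(\zeta_1,\nu)$, hence $I_k$. By Lemma
\ref{twofacts}, they are logarithmic at $p'$, and $(\zeta_1,\nu)A_{p'}$ is
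principal.

If $\nu\in\zeta_1\mm_{p'}$, then $(H,c_1,\nu,S)$ is an annulus at $p'$.
This covers the case $|S|=1$.

Otherwise $\nu\ne0$ and $w:=\zeta_1/\nu\in A_{p'}$. Let $w_0\in\C$ be the
value of $w$ at $p'$, and put
$$c_2:=c_1+w_0\nu,\qquad S_2:=\{i\in S\mid a_i-c_2\in\nu\mm\}.$$
Then $z-c_2\in\nu\mm_{p'}$. We have $a_i-c_2\sim\nu$ for $i\in S-S_2$, and
$a_i-c_2\sim a_i-c$ for $i\notin S$. Also $S_2\ne S$, since $\nu$
generates the ideal (\ref{principal}). So $c_2,\nu,S_2$ satisfy (F1) and
the disc condition, and $|S_2|\leq d-k$.

If $w_0=0$, then $(H,c_2,\nu,S_2)$ is a frame, with fields
(\ref{newfields}).

\textit{If $w_0\ne0$, the group has to be reduced.} Let $H_2$ be the
stabilizer of $\nu$ in $H$. By (\ref{normal}), $w^e=\zeta_1^e/\nu^e$ is a
unit of $\OO_{p'}$. Its $e$-th roots lie in $\OO_{p'}$, so $w$ and
$\nu=\zeta_1/w$ do too. The field $\Frac A^{H_2}$ is generated by $\nu$
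over $\Frac A^H$. Hence $A^{H_2}\subset\OO_{p'}$, by (\ref{normal}) again.
For $h\in(\nu A)^{H_2}$, the field
$$h\,\pt_z=(h/\nu)\,w^{-1}\cdot\zeta_1\pt_z$$
is therefore logarithmic at $p'$. So are
$\xi_j^{c_2}=\xi_j^{c_1}+w_0\xi_j(\nu)\pt_z$ and
$(z-c_2)\pt_z=\zeta_1\pt_z-w_0\nu\pt_z$. Thus $(H_2,c_2,\nu,S_2)$ is a
frame.

\medskip

In every case, the fields lifted from $p$ include $m$ fields which project
onto $\pt/\pt t_1,\dots,\pt/\pt t_m$. They are tangent to the centres,
which proves the last assertion.
\end{proof}

\section{The Trivialization Downstairs}\label{Down}

This section follows \cite{PP}. We give the short proofs, since the exact
form of the formula is needed later.

For $\omega,\theta\in\C^d$, let $\pi_k(\omega):=\sum_i\omega_i^k$ and
\begin{equation}\label{lambda}
\lambda_i(\omega,\theta):=
\frac{\sum_{k=1}^d\theta_k\,\omega_i^k\,\pi_k(\omega)^{e/k-1}}
{\sum_{k=1}^d\theta_k\,\pi_k(\omega)^{e/k}},\qquad\text{so that}\quad
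\sum_i\lambda_i=1.
\end{equation}
This is homogeneous of degree $0$ in $\omega$, and in $\theta$. Write
$\lambda_i(\omega)$ for its value at
$\theta_k=\overline{\pi_k(\omega)}{}^{\,e/k}$. The denominator is then
positive for $\omega\ne0$, and $\lambda_i(\omega)/\omega_i$ is smooth and
homogeneous of degree $-1$ on $\C^d-\{0\}$.

Take $a,b\in\C^d$. Put $\delta_i:=b_i-a_i$, and assume
\begin{equation}\label{close}
|\delta_i-\delta_j|\leq\kappa\,|a_i-a_j|\quad\text{for all }i,j.
\end{equation}
With $v_i:=1/(z-a_i)$, define
\begin{equation}\label{psi}
\psi_{a,b}(z):=z+\sum_i\lambda_i(v)\,\delta_i\quad(z\ne a_1,\dots,a_d),
\qquad\psi_{a,b}(a_i):=b_i.
\end{equation}

\begin{lem}\label{interp}
If $\kappa=\kappa(d)<1$ is small enough, $\psi_{a,b}:\C\to\C$ is
injective. Moreover $\psi_{a,b}(z)$ is continuous in $(z,a,b)$ on the set
\textup{(\ref{close})}.
\end{lem}

\begin{proof}
Let $a_j$ be a point nearest to $z$. By homogeneity, with $C$ depending
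only on $d$,
$$|\lambda_i(v)|\leq C|v_i|\,|z-a_j|,\qquad
\|\nabla_z\lambda_i(v)\|\leq C|v_i|.$$
Also $|\delta_i-\delta_j|\leq2\kappa/|v_i|$. Since
$\psi_{a,b}(z)-z-\delta_j=\sum\lambda_i(v)(\delta_i-\delta_j)$, we get
$$|\psi_{a,b}(z)-z-\delta_j|\leq2dC\kappa\,|z-a_j|,\qquad
\|\nabla_z(\psi_{a,b}-z)\|\leq2dC\kappa.$$
The first inequality gives continuity at the points where $z$ is one of
the $a_i$; elsewhere continuity is clear. The second then shows that
$\psi_{a,b}-z$ is a contraction when $2dC\kappa<1$.
\end{proof}

Return to the coordinates at $q\in N$. For small $\tau\in\C^{n-1+m}$, let
$\gamma_\tau:=\exp(\sum\tau_j\xi_j)$. It multiplies $y_j$ by
$\exp\tau_j$ for $j\leq r$, and adds $\tau_j$ to $y_j$ for $j>r$. It acts
on the ramified cover, commuting with $G$. For $g\in A$ put
$$\Delta g:=g\circ\gamma_\tau-g\in A\{\tau\}.$$
If $\mu$ is a monomial, and $(\tau)$ is the ideal of the $\tau_j$, then
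\begin{equation}\label{Delta}
g\in\mu A\quad\text{implies}\quad\Delta g\in\mu\,(\tau)A\{\tau\}.
\end{equation}
Since $\tPhi'$ is logarithmic, for $\beta\in N_0$ near $q$ we can write
\begin{equation}\label{tau}
\tPhi'(\beta,t)=\gamma_{\tau(\beta,t)}(\beta),\qquad\tau(\beta,0)=0,
\end{equation}
where $\tau(\beta,t)$ is real analytic, and holomorphic in $t$.

Take a point $\hat\beta$ of the cover over $\beta$, and write
$\sigma'(\beta)=(x',0)$. The numbers $a_i(\hat\beta)$ are the roots of
$F_n$ over $(x',0)$. The numbers
$b_i(t):=a_i(\gamma_{\tau(\beta,t)}\hat\beta)$ are the roots over
$\Phi'(x',t)$. By (\ref{Delta}), applied to $a_i-a_j$, they satisfy
(\ref{close}) for $t$ in a small polydisc. By compactness, finitely many
$q$ and one polydisc suffice.

By (\ref{close}), $b_i(t)=b_j(t)$ if and only if $a_i=a_j$. Hence $b_i(t)$
is the \textit{only} continuous root of $F_n$ along
$t\mapsto\Phi'(x',t)$ which starts at $a_i$. So the unordered family of
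pairs $(a_i,b_i(t))$ depends only on $(x',t)$, and we can define
$$\Phi_t(x',z):=(\Phi'_t(x'),\ \psi_{a,b(t)}(z)).$$

Finitely many compact pieces of the covers map onto a neighbourhood of
$x'=0$, and $a$, $b$ are continuous on them. By Lemma \ref{interp},
$\Phi$ is continuous and injective. \textit{By invariance of domain it is
a homeomorphism-germ.} Clearly $\Phi_0=\id$.

\section{Proof Of The Blow-analytic Deformation Theorem}\label{ProofMain}

Take $M:=M^d$. Then $E^d=\sigma^{-1}(V(F))=E$. The assertion on the
centres follows from the induction hypothesis and the Fundamental Lemma.
The divisor $E$ has smooth components and normal crossings. The fields of
the frames include lifts of the $\pt/\pt t_j$ tangent to $E$, so the
crossings are relative. This proves (1).

\medskip

\textit{We now lift $\Phi$.} Take $p\in M$ over the origin, and over
$q\in N$. Its frame $(H,c,\mu,S)$ is an annulus, or a disc with
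$S=\emptyset$. We work in a ring $B$, with a scale $\chi$, defined by
$$B:=A_p,\quad\chi:=\zeta\quad\text{(annulus)};\qquad
B:=A\{w\},\quad\chi:=\mu\quad\text{(disc)}.$$
For a disc, $w$ is a new variable and $z$ stands for $c+\mu w$. We map $B$
to $A_p$ by $w\mapsto\zeta/\mu\in\mm_p$, and let $H$ act on $B$ so that
$\mu w$ is fixed.

An automorphism of $A_p$ over $\OO_p$ fixes $A^H$ and $\zeta$, so it acts
on $A$ through an element of $H$. Call an element of $B$
\textit{invariant} if it is fixed by all these automorphisms (annulus), or
by $H$ (disc). In both cases \textit{invariant elements give elements of}
$\OO_p$. The same holds with additional holomorphic parameters.

\medskip

\textit{Step One. We treat the anti-holomorphic part of \textup{(\ref{psi})}
as a parameter.}

By (F1) and (F2), the $\omega_i:=\chi/(z-a_i)$ lie in $B$, and one of them
is a unit. Hence some $\pi_{k_0}(\omega)$ is a unit. The quotients
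$$\rho_k:=\pi_k(\omega)^{e/k}/\pi_{k_0}(\omega)^{e/k_0}
=\pi_k(v)^{e/k}/\pi_{k_0}(v)^{e/k_0}$$
are invariant, so they lie in $\OO_p$. Outside $E$, by homogeneity,
\begin{equation}\label{freeze}
\lambda_i(v)=\lambda_i(\omega,\bar\rho).
\end{equation}

Let $\theta$ be a free variable near $\overline{\rho(p)}$; power series in
$\theta$ are centred at that point. The denominator of
$\lambda_i(\omega,\theta)$ is a unit, since its value at the centre is a
non-zero multiple of $\sum|\rho_k(p)|^2$. Thus
$\lambda_i(\omega,\theta)\in\omega_iB\{\theta\}$.

By (\ref{Delta}), (F1) and (F2), we have
$\Delta(a_i-c)\in(z-a_i)(\tau)B\{\tau\}$ for every $i$. Therefore
\begin{equation}\label{R}
R:=\sum_i\lambda_i(\omega,\theta)\,\Delta(a_i-c)\ \in\
\chi\,(\tau)B\{\tau,\theta\}.
\end{equation}
This element is invariant, because $H$ fixes $c$, permutes the roots, and
commutes with $\Delta$.

\medskip

\textit{Step Two. We decompose $R$ along the fields of the frame}:
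\begin{equation}\label{decomp}
R=R_0\,\zeta+\sum_{l\geq1}R_l\,h_l,\qquad h_l\in(\mu A)^H,
\end{equation}
where the sum is finite, and $R_0,R_l\in\OO_p\{\tau,\theta\}$ vanish at
$\tau=0$.

For an annulus take $R_0:=R/\zeta$, and no $h_l$.

For a disc, $R|_{w=0}$ is an invariant element of
$\mu(\tau)A\{\tau,\theta\}$. The difference $R-R|_{w=0}$ is divisible by
$\mu w=\zeta$, and the quotient $R_0$ is invariant. The module
$\mu A\{\tau,\theta\}$ is free over $\OO_q\{\tau,\theta\}$, with a finite
basis of monomials, and $H$ multiplies each of them by a character. So
$R|_{w=0}$ is a combination of the invariant members $h_l$ of this basis.
This proves (\ref{decomp}).

\medskip

\textit{Step Three. We integrate.} Starting from $\alpha\in M$ near $p$,
follow the field $\zeta\pt_z$ for time $s_0$, then $\sum s_lh_l\pt_z$ for
time $1$, then $\sum\tau_j\xi_j^c$ for time $1$. By (F3), the end point
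$\Theta(\alpha;s,\tau)$ is holomorphic near $(p;0,0)$, and $\Theta$
multiplies the equation of each component of $E$ by a unit.

The first two fields annihilate $A^H$. The third annihilates $\zeta$, and
acts on $A^H$ as $\sum\tau_j\xi_j$. Hence $\Theta$ covers $\gamma_\tau$ on
$N$, and
$$z\circ\Theta=c+\Delta c+\exp(s_0)\,\zeta+\sum s_lh_l.$$
Substitute $s_0:=\log(1+R_0)$ and $s_l:=R_l$, evaluated at
$(\alpha,\tau,\theta)$. We obtain a holomorphic map
$\Psi(\alpha,\tau,\theta)$, with $\Psi(\alpha,0,\theta)=\alpha$. Since
$\sum\lambda_i=1$,
\begin{equation}\label{zPsi}
z\circ\Psi=z+\Delta c+R=z+\sum_i\lambda_i(\omega,\theta)\,\Delta a_i.
\end{equation}

Finally, for $\alpha\in M_0$ near $p$, with image $\beta\in N_0$, define
$$\tPhi(\alpha,t):=\Psi\bigl(\alpha,\ \tau(\beta,t),\
\overline{\rho(\alpha)}\,\bigr).$$
This map is real analytic, holomorphic in $t$, equal to $\alpha$ at $t=0$,
and satisfies (\ref{log}). By (\ref{tau}), (\ref{freeze}) and
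(\ref{zPsi}), we have $\sigma\circ\tPhi=\Phi\circ(\sigma\times\id)$ for
$\alpha\notin E$. By continuity this holds for all $\alpha$.

As $\sigma$ is injective outside $E$, the maps so defined near different
points $p$ agree on dense sets. They glue to a logarithmic isotopy. For a
factor $g$ of $F$, $g\circ\sigma$ is locally a unit times a product of
powers of equations of components of $E$. So (2) follows from (\ref{log}).

\medskip

For (3), we have $\Phi'_t(0)=0$ by induction. Over $x'=0$ all the $a_i$
vanish, so the $b_i(t)$ are equal to one another. One of them is $0$ by
hypothesis, whence $\Phi_t(0)=0$. If $F_1=x_1$, then at the first stage
$a=b=0$ and $\psi_{a,b}=\id$.

For (4), the ideals $\CJ_k$ are invariant under conjugation. Hence so are
the centres and the exceptional divisors. The latter are smooth, so each
branch of $E$ at a real point is real. Formula (\ref{psi}) commutes with
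conjugation. Therefore $\Phi$ does, and so does $\tPhi$, by density. The
theorem is proved.

\begin{proof}[Proof of Corollary \ref{fibering}]
Take the product of non-zero generators of the ideals of the given sets.
After a linear change of coordinates, let $F_n$ be its Weierstrass
polynomial, and $F_{i-1}$ that of the discriminant of the square-free part
of $F_i$. Partition a small polydisc according to the set
$I:=\{i\mid F_i=0\}$, and take connected components.

Move a given point to the origin, and regard the $x_i$, $i\notin I$, as
the parameters $t$. The Weierstrass polynomials at this point of the
$F_i$, $i\in I$, form a Zariski system. Their common zero set is the piece
through the point. It meets $t=0$ only at the origin, so by (2) it is the
graph of the analytic map $t\mapsto\Phi_t(0)$. Each generator is locally a
factor of $F$, so $\Phi$ trivializes the given sets.
\end{proof}

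\section{Proof Of The Finiteness And Countability Theorems}

To preserve the values of a function, we make the value the \textit{first}
coordinate $x_0$, as in \cite{varchenko}, \cite{BPR}, \cite{PP}.

Call a family $f(x,t)$, $f(0,t)\equiv0$, \textit{prepared} at $t_0$ if
there is a Zariski system $x_0,W_1,\dots,W_n$ in the variables
$(x_0,x_1,\dots,x_n)$, with parameter near $t_0$, such that
$W_n\sim x_0-f$, and each $W_i$ of positive degree vanishes at
$(x_0,x)=0$ for all $t$. For $\K=\R$ the $W_i$ must be real.

\begin{lem}\label{graph}
A prepared family is blow-analytically trivial.
\end{lem}

\begin{proof}
Apply the Deformation Theorem, with $t_0=0$. The homeomorphism $\Phi$
preserves $x_0$, the origin, and the graph $\Gamma:=V(W_n)$. Identifying
$\Gamma$ with $\C^n\times T$, we get $h_t$ with $h_t(0)=0$ and
$f(h_t(x),t)=f(x,0)$.

The strict transform $\tG$ is a component of $E$. So it is smooth and
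submersive over $T$, and $\tPhi$ maps $\tG_0\times T$ isomorphically onto
it. The map $\sigma$ is an open embedding outside the union $E'$ of the
components of $E$ which it contracts, and $\tG$ is not one of these. As
the crossings are relative, $E'\cap\tG_t$ is nowhere dense in $\tG_t$.
Hence $\tG_t\to\Gamma_t$ is a modification.

In the real case, a real point outside $\sigma(E'\cap\tG_t)$ has a single
inverse image, which must be real. These points are dense. By properness
the map of real loci is surjective, so it is a real modification.
\end{proof}

For a monic polynomial $W$ with roots $a_1,\dots,a_d$, let
$$\disc_jW:=\sum_{|J|=j}\ \prod_{k<l,\ k,l\in J}(a_k-a_l)^2,\qquad
0\leq j\leq d.$$
These are polynomials in the coefficients of $W$. The number of distinct
roots of $W$ is the largest $j$ with $\disc_jW\ne0$.

\begin{lem}\label{generic}
Let $P$ be a complex manifold, $f$ as in the Finiteness Theorem, and
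$Z\subset P$ an irreducible closed analytic set over which $f\not\equiv0$.
There are a real linear change of $x$, and $\delta\in\OO(P)$ not
identically zero on $Z$, such that the family over $Z$ is prepared at
every smooth point $t_0$ of $Z$ with $\delta(t_0)\ne0$.
\end{lem}

\begin{proof}
Call a power series in $x_0,\dots,x_i$ \textit{admissible} if its
coefficients lie in the domain $\OO(P)|_Z[1/\delta]$, and it defines a
holomorphic germ at $(0,t_0)$ for every such $t_0$. We begin with
$\delta:=1$ and $g_n:=x_0-f$.

Let $g_i\ne0$ be admissible. Write $g_i=x_0^{q_i}g_i'$ with
$g_i'|_{x_0=0}\ne0$, and let $d_i$ be the order of this restriction. After
a real linear change of $x_1,\dots,x_i$, its coefficient of $x_i^{d_i}$ is
non-zero. (For $i=0$ take the constant term.) Multiply $\delta$ by the
numerator of this coefficient.

Formal Weierstrass preparation gives $g_i'=u_iW_i$, where $u_i$ is a unit,
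$W_0=1$, and $W_i=x_i^{d_i}$ when $x_0=\cdots=x_{i-1}=0$. By uniqueness it
agrees with the analytic preparation at each $t_0$, so $W_i$ is
admissible. For $i\geq1$, let $j_i$ be the largest index with
$\disc_{j_i}W_i\ne0$, and continue with $g_{i-1}:=\disc_{j_i}W_i$. We end
with
\begin{equation}\label{tower}
\disc_jW_i=0\quad(j>j_i),\qquad
\disc_{j_i}W_i=x_0^{q_{i-1}}u_{i-1}W_{i-1},\qquad1\leq i\leq n.
\end{equation}
Hence $x_0,W_1,\dots,W_n$ is a Zariski system.
\end{proof}

\textit{We now prove the Finiteness Theorem.} First let $\K=\C$. Given
$P_j$, of dimension at most $j$, let $P_{j-1}$ be the union of its
singular locus, its components of dimension less than $j$, and the sets
$Z\cap V(\delta)$. Here $Z$ runs over the $j$-dimensional components over
which $f\not\equiv0$. Lemmas \ref{generic} and \ref{graph} give the
triviality along $P_j-P_{j-1}$. (Where $f\equiv0$ there is nothing to
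prove.)

For $\K=\R$, do the same on a complexification of $P$ to which $f$
extends, adding to each $P_{j-1}$ its conjugate. At a real point of
$P_j-P_{j-1}$ the germ of $P_j$ is real, and so are the $W_i$, by
uniqueness of preparation. Now take real loci. The real strata are
semi-analytic, so only finitely many of their connected components meet a
compact set. On each component the blow-analytic type is constant. This
finishes the proof.

\medskip

For the Countability Theorem we use the deformation to a Nash germ due to
Bilski, Parusi\'nski and Rond. It rests on the following result of
\cite{BPR}.

\begin{Nested}
Let $Y(X)$ be a convergent power series solution of a polynomial system
$Q(X,Y)=0$ over $\K$, where $Y_l$ depends only on $X_1,\dots,X_{n(l)}$.
There are algebraic power series $\hat Y_l(X,Z)$, and convergent series
$Z_k(X)$ vanishing at $0$, such that
$$Q(X,\hat Y(X,Z))\equiv0,\qquad Y(X)=\hat Y(X,Z(X)).$$
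Moreover $\hat Y_l$ involves only $X_1,\dots,X_{n(l)}$, and variables
$Z_k$ for which $Z_k(X)$ depends only on $X_1,\dots,X_{n(l)}$.
\end{Nested}

Take a real germ $f\not\equiv0$, and apply Lemma \ref{generic} with $P$ a
point. Regard (\ref{tower}) as a polynomial system over $\R$, with
$X=(x_0,\dots,x_n)$. The unknowns are the units $u_{i-1}$ and the
coefficients of the $W_i$, which depend only on $x_0,\dots,x_{i-1}$.

Let $Z^{lin}$ be the linear part of $Z(X)$, and substitute
$Z^{lin}+t(Z(X)-Z^{lin})$ for $Z$ in $\hat Y$. This gives solutions of
(\ref{tower}), analytic in $t$ near $[0,1]$, whose $1$-jets at $X=0$ do
not depend on $t$. So the $u_i$ remain units, the $W_i$ remain Weierstrass
polynomials, and $\pt W_n/\pt x_0(0)$ remains non-zero. Hence
$W_n\sim x_0-f_t(x)$, where the family $f_t$ is prepared at every
$t\in[0,1]$. Here $f_1=f$, and $f_0$ is a Nash germ. By Lemma \ref{graph}
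and transitivity, they are blow-analytically equivalent.

By the Artin--Mazur Theorem (\cite{BCR}), a Nash germ vanishing at $0$ is
the first component of the solution $Y(x)$, $Y(0)=0$, of a polynomial
system $Q(x,Y)=0$ with $Q(0,0)=0$ and $\pt Q/\pt Y(0,0)$ invertible. The
systems of a given size and bounded degree form an open subset of a
Euclidean space, and their solutions form an analytic family. There are
countably many such families. By the Finiteness Theorem each contains only
countably many types. The Countability Theorem follows.

\section{Appendix 1. Canonical Principalization}\label{App1}

We use Hironaka's theorem in the following form (\cite{BM2},
\cite{wlodarczyk}).

\begin{Princ}
Let $\CI$ be a coherent ideal, with nowhere dense zero set, on a complex
manifold $X$. Over a neighbourhood of any compact set there is a canonical
finite sequence of blowings-up $X'\to X$, with smooth centres lying over
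$V(\CI)$, centres of codimension one being allowed, such that:
\begin{enumerate}
\item the exceptional divisors are smooth and have normal crossings, and
$\CI\OO_{X'}$ is the ideal of a divisor whose support is their union;
\item the sequence commutes with isomorphisms between open sets, up to the
omission of empty centres;
\item if $X$ and $\CI$ are defined over $\R$, then so are the centres.
\end{enumerate}
\end{Princ}

The next lemma is a standard consequence.

\begin{lem}\label{liftfield}
Let $\eta$ be a holomorphic vector field at $p\in X$ whose local flow
preserves $\CI$. Near the fibre over $p$, $\eta$ lifts to every stage, is
tangent to every centre, and on $X'$ is tangent to $V(\CI\OO_{X'})$.
\end{lem}

\begin{proof}
Choose a neighbourhood $U$ of $p$ over which the only non-empty centres
are those meeting the fibre over $p$. Let $\varphi_s$ be the flow. For a
smaller neighbourhood $U_0$, and small $s$, we have
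$p\in\varphi_s(U_0)\subset U$. So the same blowings-up are omitted over
$U_0$ and over $\varphi_s(U_0)$. By (2), $\varphi_s$ lifts to each stage
and preserves its centre. A vector field tangent to a smooth centre lifts
to the blowing-up, so we can proceed by induction. On $X'$ the flow
preserves $\CI\OO_{X'}$.
\end{proof}

\section{Appendix 2. Simultaneous Resolution Is Not Enough}\label{App2}

It is asked in the introduction of \cite{PP} whether equi-resolubility
implies topological triviality. The family $Q_2$ in (\ref{twofamilies})
shows that it does not. Let $V_t\subset\C^4$ be the cone $Q_2=0$. Its
singular locus is the plane $x=y=0$.

Blow up $\{0\}\times T$, then the strict transform of
$\{x=y=0\}$. Write $(x,y)=r(X,Y)$. For each $t$, the first exceptional
divisor becomes a bundle of projective planes $[u:v:r]$ over the line
$[X:Y]$. The second exceptional divisor and the strict transform of $V_t$
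are the inverse images, from this bundle, of
$$r=0\qquad\text{and}\qquad u(X^3+tXY^2)+vY^3=0.$$
In every plane these are two distinct lines. Hence the total transform has
relative normal crossings, and the inverse image of $\{0\}\times T$ is one
of its components.

Away from the origin the strict transform is smooth and finite over $V_t$,
so it is the normalization. Thus the number of branches of $V_t$ at a
point $(u,v)\ne0$ of the singular plane is the number of distinct roots
$[X:Y]$ of the above cubic.

For $t=0$ this number is $1$ or $3$, and $V_0$ has one branch at every
other point. For $t\ne0$ it is $2$ along the lines $4t^3u^2+27v^2=0$. The
number of local branches is the rank of the top local homology group, so
the germs $(V_0,0)$ and $(V_t,0)$ are not homeomorphic. In the language of
\cite{KP}, the cause is that $X^3+tX$ is not Morse stable.

\end{document}
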